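\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\per}[1]{[\![#1]\!]}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{rk}[proposition]{Remark}
\newtheorem{step}{Step}

\begin{document}

\title[Collapsing metrics of special holonomy]{Liouville theorems and $\varepsilon$-regularity for\\ collapsing metrics of special holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

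\begin{abstract}
Let $M$ be a complete Calabi-Yau, $G_2$ or ${\rm Spin}(7)$ manifold. Suppose that a large ball in $M$ is Gromov-Hausdorff close to a ball in $\R^k$, and that a definite fraction of its volume looks like $\R^k\times Y$ at unit scale, where $Y$ is closed with $b_1(Y)=0$. We prove that the entire ball is then smoothly fibred by almost isometric copies of one such $Y$. It follows that a torsion-free $G_2$-structure on $\R^3\times K3$ whose metric is uniformly equivalent to a product is a product. It also follows that collapse of $G_2$-manifolds along smooth $K3$ surfaces forces a coassociative fibration and Donaldson's maximal submanifold equation.
\end{abstract}
\maketitle

\section{Introduction}

Our main result is the following regularity theorem for Ricci-flat metrics that collapse along fibres which need not be flat. We say that $(M^n,g)$ has \emph{special holonomy} if its holonomy group lies in ${\rm SU}(n/2)$, in $G_2$ ($n=7$) or in ${\rm Spin}(7)$ ($n=8$). Closeness of pointed spaces refers to the pointed Gromov-Hausdorff distance, and $B^k_r$ is a ball in $\R^k$.

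\begin{mtheorem}\label{A}
Let $1\le k<n$. Let $\cY$ be a Gromov-Hausdorff compact set of closed connected Ricci-flat $(n-k)$-manifolds with $b_1=0$. For all $\kappa,\eta>0$ there are $\varepsilon,C>0$ with the following property. Let $(M^n,g)$ be complete with special holonomy, let $p\in M$ and $R\ge 1/\varepsilon$, and assume:

{\rm (a)} $(M,R^{-2}g,p)$ is $\varepsilon$-close to $\R^k$.

{\rm (b)} The points $x\in B_R(p)$ for which $(M,g,x)$ is $\varepsilon$-close to some $\R^k\times Y$ with $Y\in\cY$ have total volume at least $\kappa\vol B_R(p)$.

\noindent Then there are $Y\in\cY$, an open set $T\supset B_R(p)$ and a harmonic map $b:T\to B^k_{3R/2}$ such that:

{\rm (1)} $b$ is a trivial fibre bundle with fibre $Y$.

{\rm (2)} Every fibre has a neighbourhood $B^k_{1/\eta}\times Y$ on which $g$ is $\eta$-close in $C^{10}$ to the product metric. In particular $|{\rm Rm}|\le C$ on $T$.

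{\rm (3)} $|\nabla^2b|\le C/R$ on $T$.
\end{mtheorem}

The radius $R$ may be arbitrarily large compared with $1/\varepsilon$. Nothing is assumed at unit scale about the rest of the ball, which a priori could contain singular fibres or complicated topology. The Taub-NUT metric shows that the condition $b_1=0$ cannot be dropped (Remark \ref{r:tn}). Letting $R\to\infty$ leads to two Liouville theorems, the second of which has no hypothesis on the tangent cone.

\begin{mtheorem}\label{B}
{\rm (1)} Let $(M^n,g)$ be complete with special holonomy, and let $\R^k$, $1\le k<n$, be one of its tangent cones at infinity. Assume that whenever a sequence $(M,g,x_i)$ converges to a product $\R^k\times Y$, the factor $Y$ is a closed smooth $(n-k)$-manifold with $b_1(Y)=0$. Then $M$ is itself isometric to such a product.

{\rm (2)} Let $g$ be the metric of a torsion-free $G_2$-structure on $\R^3\times K3$. If $C^{-1}g_P\le g\le Cg_P$, where $g_P$ is the product of the Euclidean metric and any metric on $K3$, then $g$ is isometric to the product of Euclidean $\R^3$ and a hyperk\"ahler $K3$ surface.
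\end{mtheorem}

Theorem \ref{A} also describes collapsed limits. Recall that a Ricci limit space $(X,\nu)$ has a dimension $k$, characterized by the property that the tangent cone at $\nu$-almost every point is $\R^k$ \cite{CoN}.

\begin{mtheorem}\label{C}
Let $(M_i^n,g_i,p_i)$ be complete with special holonomy. Suppose that these spaces, with the measures $\nu_i=\vol/\vol B_1(p_i)$, converge to a limit $(X,\nu)$ of dimension $1\le k<n$. Let $t_i\to0$, and let $S_i\subset M_i$ be sets with $\nu_i|_{S_i}\to\nu'$. Assume that for all $x_i\in S_i$, every subsequential limit of $(M_i,t_i^{-2}g_i,x_i)$ has the form $\R^k\times Y$ with $Y$ a closed smooth $(n-k)$-manifold and $b_1(Y)=0$. Then there is an open set $U\subset X$ with $\nu'(X\setminus U)=0$ such that:

{\rm (1)} $U$ is a $C^{1,\alpha}$ Riemannian manifold. Near each point of $U$, and for all large $i$, $M_i$ is a smooth fibre bundle over a $k$-ball, with $|{\rm Rm}|\le Ct_i^{-2}$ and with fibres of bounded second fundamental form.

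{\rm (2)} In the $G_2$ case with $k=3$, these regions are fibred by coassociative $K3$ surfaces, and $U$ is locally isometric to a smooth maximal spacelike submanifold of $H^2(K3,\R)=\R^{3,19}$.
\end{mtheorem}

Our starting point is Hein's theorem \cite{Hein} that a Ricci-flat K\"ahler form on $\C^m\times Y$ which is uniformly equivalent to a product form is a product up to an automorphism (see also \cite{LLZ}). Hein and Tosatti \cite{HT1,HT2} used it to prove smooth convergence of collapsing Calabi-Yau metrics away from singular fibres. These works rely on a fixed holomorphic fibration, on the complex Monge-Amp\`ere equation and on two-sided bounds for the metric. Theorem \ref{A} uses none of these. Even in the Calabi-Yau case it allows the complex structure to vary and does not assume that a fibration exists.

On the Riemannian side, the case $k=n$ is Anderson's theorem \cite{An}. The collapsed $\varepsilon$-regularity theorems of Cheeger-Tian \cite{CT} and Naber-Zhang \cite{NZ} bound the curvature at the scale of the base, so they concern infranil fibres. Dai's positive mass theorem \cite{Dai} gives rigidity for metrics that converge to $\R^k\times Y$ outside a compact set at a definite rate. Donaldson \cite{Don} derived the maximal submanifold equation as the formal adiabatic limit of coassociative $K3$ fibrations. Theorem \ref{C}(2) proves that the fibration and the equation necessarily arise.

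We now describe the idea of the proof. If $f$ is harmonic and $\varphi$ is a parallel form, then $\nabla^2f$ acts on $\varphi$ to give Harvey and Lawson's exact form $d(\nabla f\lrcorner\varphi)$ \cite{HL}. This form is also coexact. Thus, if $b$ is a system of harmonic coordinates along $\R^k$, the energy density $|\nabla^2b|^2$ is comparable to an exact top-degree form. Its integral over a region of unknown geometry can therefore be computed on the surrounding good fibres. There it is controlled by the periods $u$ of the parallel forms, and these turn out to be harmonic up to quadratic errors. Together these facts show that a truncation $F$ of $|u-u_0|^2$ satisfies
\[
\Delta F\ge c|\nabla^2b|^2+(\text{a small divergence})
\]
on the whole ball, including its bad part. As in \cite{Hein}, heat kernel bounds then turn smallness on average into smallness everywhere.

Section \ref{s:outline} divides the argument into six steps and carries out the first. Section \ref{s:proofs} contains the proofs of the other five.

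\section{Outline}\label{s:outline}

A manifold with special holonomy carries a list $\varphi=(\varphi^1,\dots,\varphi^N)$ of parallel forms, consisting of the defining forms followed by their Hodge duals. The defining forms are the K\"ahler form and the real and imaginary parts of a normalized holomorphic volume form, or the $G_2$ $3$-form, or the Cayley $4$-form. The stabilizer of $\varphi$ in ${\rm GL}(n,\R)$ is ${\rm SU}(n/2)$, $G_2$ or ${\rm Spin}(7)$, and it acts irreducibly on $\R^n$. An endomorphism $S$ acts on forms by $S\cdot\omega=\sum e^i\wedge(Se_i\lrcorner\omega)$. Skew endomorphisms commute with $*$, while symmetric ones satisfy
\begin{equation}\label{e:alg}
S\cdot{*\omega}=*\big((\tr S)\omega-S\cdot\omega\big),\qquad \sum_a|S\cdot\varphi^a|^2\ge c|S|^2 .
\end{equation}

For a harmonic map $b=(b_1,\dots,b_k)$ put $A^{ij}=\langle\nabla b_i,\nabla b_j\rangle$, $H_j=\nabla^2b_j$ and $H=(H_j)$. We call $b$ \emph{$\delta$-splitting} on $B_r(x)$ if $|\nabla b_j|\le2$ and $\avg_{B_r(x)}(|A-I|+r^2|H|^2)\le\delta$. We use the following facts about complete Ricci-flat manifolds \cite{An,CC1,CC2,CN}.

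(S1) If $(M,R^{-2}g,p)$ is close enough to $\R^k$, then $B_{10R}(p)$ carries a $\delta$-splitting map. Conversely, if $(M_i,x_i)\to Z$ and the maps $b^i$ are $o(1)$-splitting on $B_r(x_i)$ for every $r$, then $Z=\R^k\times Z'$ and $b^i-b^i(x_i)$ subconverges to the projection.

(S2) A $\delta$-splitting map on $B_{10R}(p)$ is $\sqrt\delta$-splitting on $B_r(x)$ for all $r\le R$ and all $x\in B_R(p)$ outside a set of relative volume $C\sqrt\delta$. This is the weak type maximal inequality.

(S3) A noncollapsed limit is smooth on a connected open set, the convergence is smooth there, and the complement has Hausdorff codimension at least $4$.

\begin{step}\label{1}
Choose a splitting map $b$ on $B_{10R}(p)$ and write its energy as an exact form. Cartan's formula, \eqref{e:alg} and $\tr H_j=0$ give
\begin{equation}\label{e:cartan}
d(\nabla b_j\lrcorner\varphi^a)=H_j\cdot\varphi^a,\qquad d(\nabla b_j\lrcorner{*\varphi^a})=-{*(H_j\cdot\varphi^a)} .
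\end{equation}
Hence the form $\Xi=-\sum_{j,a}(\nabla b_j\lrcorner\varphi^a)\wedge d(\nabla b_j\lrcorner{*\varphi^a})$ satisfies, at every point,
\begin{equation}\label{e:exact}
d\Xi=e\,\vol,\qquad c|H|^2\le e\le C|H|^2,\qquad |\Xi|\le C|H| .
\end{equation}
\end{step}

\begin{step}\label{2}
Restrict to the good set, where $(g,\varphi,b)$ is close to a fixed product model, and define the periods $u$ of the fibres.

\emph{Step 2.1.} Prove that passing to fibrewise cohomology commutes with $d$ up to errors quadratic in $H$. This is the main use of $b_1(Y)=0$.

\emph{Step 2.2.} Prove that, up to such errors, the fibre volume is constant and $u$ is harmonic.
\end{step}

\begin{step}\label{3}
Prove that a good point at which $H$ is small and $u$ is close to its model value $u_0$ lies deep inside the good set. This is a local Torelli theorem. It allows us to use cutoff functions built from $u$ and $H$ without knowing anything about the bad set.
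\end{step}

\begin{step}\label{4}
Combine Steps \ref{1} and \ref{2} to construct an almost subharmonic function $F\ge0$ which is small exactly where $M$ is close to the model.
\end{step}

\begin{step}\label{5}
Deduce Theorem \ref{A}.

\emph{Step 5.1.} Test against a truncated Green's function to show that $F$ is small everywhere if it is small on average.

\emph{Step 5.2.} Now that every point is good, prove the bound $|H|\le C/R$.
\end{step}

\begin{step}\label{6}
Deduce Theorems \ref{B} and \ref{C}. For Theorem \ref{B}(2), the periods supply three harmonic functions of linear growth on a tangent cone at infinity, and these force a Euclidean blow-down.
\end{step}

\section{Proofs}\label{s:proofs}

A \emph{model} is a product $\R^k\times Y$, where $Y$ is closed and connected with $b_1(Y)=0$, together with a metric $g_0=dz^2+g_Y$ of special holonomy and its list of forms $\varphi_0$. Until the end of Proposition \ref{p:mono} we fix one model, and constants may depend on it. We also fix a complete $(M,g,\varphi)$ of the same holonomy type and a harmonic map $b:B_{10R}(p)\to\R^k$ with $|\nabla b_j|\le2$.

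\subsection{Calculus on the good set}
A point $x$ is \emph{$\eta$-good} if there is an embedding $\Psi:B^k_{1/\eta}\times Y\to B_{10R}(p)$ such that $x\in\Psi(\{0\}\times Y)$, $b\circ\Psi=b(x)+z$, and $\Psi^*(g,\varphi)$ is within $\eta$ of $(g_0,\varphi_0)$ in $C^{10}$. Let $\eta_0$ be a small constant depending on the model, and let $\cG$ be the interior of the set of $\eta_0$-good points. It contains a neighbourhood of fixed size of every $\eta_0/2$-good point.

The set $\cG$ is foliated by the compact fibres $Y_x=\Psi(\{0\}\times Y)$. The leaf space $\cB$ is a $k$-manifold with local coordinates $z_j=b_j$, and the groups $H^*(Y_x,\R)$ form a flat bundle $\cH$ over it. Define two functions on $\cB$ by
\[
h(x)^2=\int_{\Psi(B^k_2\times Y)}|H|^2,\qquad q(x)=\int_{\Psi(B^k_1\times Y)}(1-|b-b(x)|^2)^2|H|^2 .
\]
Then $h\le C$ and $|\nabla q|\le Ch^2$. Fix $L$ such that these tubes lie in $B_L(x)$.

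We write $\cO^s$ for the class of tensors on $\cG$ or $\cB$ whose derivatives of each order $l\ge0$ are bounded by $C_lh^s$. The Einstein equation gives ${\rm Rm}\in\cO^0$. Each $H_j$ solves the Lichnerowicz equation, so $H\in\cO^1$. We call a tensor \emph{adapted} if it is built algebraically from $g$, $\varphi$ and $db$. Adapted tensors lie in $\cO^0$ and their covariant derivatives lie in $\cO^1$. Examples are the vector fields $X_j=\sum_l(A^{-1})_{jl}\nabla b_l$, which lift $\partial_j$, and the projection onto the fibres. In particular the vertical fields $[X_i,X_j]$ and the second fundamental form of the fibres lie in $\cO^1$.

Every form decomposes uniquely as $\omega=\sum_Idb^I\wedge\omega_I$, where the $\omega_I$ are \emph{vertical}, that is, annihilated by all $X_j$. Let $\Pi$ be the fibrewise harmonic projection, let $\bar f=\Pi f$ be the fibre mean of a function, and put
\[
\per{\omega}=\sum_Idz^I\otimes[\Pi\omega_I]\in\Omega^*(\cB,\cH).
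\]
Let $L_j$ be the Lie derivative of vertical tensors along $X_j$. The fibre metric has $L_j$-derivative in $\cO^1$, and the fibrewise Hodge Laplacian $\Delta_Y$ has kernel of constant dimension and a uniform spectral gap. Hence $\Pi$ and the Green operator of $\Delta_Y$ preserve $\cO^s$, and $[L_j,\Pi]$ maps $\cO^s$ to $\cO^{s+1}$. This is the setting of adiabatic Hodge theory \cite{MM}. The next proposition is Step \ref{2}.1.

\begin{proposition}\label{p:calc}
Let $\alpha$ be an adapted vertical form, $f$ an adapted function, and $v\in\cO^1$ a vertical vector field.

{\rm (a)} $\alpha-\Pi\alpha\in\cO^1$. In particular $\alpha\in\cO^1$ if $\alpha$ has degree $1$ or $\dim Y-1$.

{\rm (b)} The forms $\Pi(f\alpha)-\bar f\,\Pi\alpha$, $\Pi(v\lrcorner\alpha)$ and $\Pi(v^\flat\wedge\alpha)$ lie in $\cO^2$.

{\rm (c)} If $\omega$ is adapted or lies in $\cO^1$, then $\per{d\omega}=d\per{\omega}+\cO^2$.
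\end{proposition}

\begin{proof}
Part (a) holds because $\Delta_Y\alpha\in\cO^1$ and $b_1(Y)=0$.

For (b), let $\Phi$ be an adapted bundle map between vertical forms. We claim that $[\Delta_Y,\Phi]$ has coefficients in $\cO^1$; this is an approximate form of the commutation rule in \cite{SW}. The claim is clear for the rough Laplacian. The curvature term of $\Delta_Y$ is $\sum R_{ab}\,E_a\cdot E_b\cdot{}$, where $E_a$ is an orthonormal basis of the skew endomorphisms and $R_{ab}$ is symmetric. The Ricci identity gives $\sum_bR_{ab}E_b\cdot\Phi\in\cO^1$, and the claim follows from the symmetry of $R_{ab}$.

Now let $\gamma\in\cO^0$ be the fibrewise harmonic representative of a local flat section of $\cH$. By the claim, $\Phi\gamma-\Pi\Phi\gamma\in\cO^1$. Thus the function $\langle\alpha,\gamma\rangle$ is constant on each fibre up to $\cO^1$. Since $b_1(Y)=0$, the vertical $1$-forms $\langle\,\cdot\,\lrcorner\alpha,\gamma\rangle$ and $\langle\,\cdot^\flat\wedge\alpha,\gamma\rangle$ lie in $\cO^1$. Pairing these with $f-\bar f\in\cO^1$ and with $v$ proves (b).

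For (c), recall that
\[
d\omega_I=d_Y\omega_I+\sum_jdb_j\wedge L_j\omega_I-\sum_{i<j}db_i\wedge db_j\wedge([X_i,X_j]\lrcorner\omega_I).
\]
The projection $\Pi$ kills the first term and, by (b), maps the last term to $\cO^2$. The flat connection on $\cH$ is given by $\partial_j[\Pi\omega_I]=[\Pi L_j\Pi\omega_I]$. Finally, $\beta=\omega_I-\Pi\omega_I$ lies in $\cO^1$ and satisfies $\Pi\beta=0$, so $\Pi L_j\beta=-[L_j,\Pi]\beta\in\cO^2$.
\end{proof}

We give $\cB$ the metric $g_B$ with inverse $g_B^{ij}=\bar A^{ij}$, and define the \emph{periods}
\[
u=\big(\bar A,\per{\varphi^1},\dots,\per{\varphi^N}\big).
\]
A good chart identifies $\cH$ with $H^*(Y,\R)$. If $\eta_0$ is small, then by Arzel\`a-Ascoli any two good charts of a fibre differ, up to homotopy, by an isometry of $Y$ preserving all components of $\varphi_0$. Such an isometry preserves the $L^2$ metric on $H^*(Y,\R)$ and the periods $u_0$ of the model. Therefore $\cH$ has a flat metric, $u_0$ is a global flat section, and $\rho=|u-u_0|$ is well defined on $\cG$. We do not need the monodromy of $\cH$ to be trivial.

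\subsection{The periods are almost harmonic}
The next two propositions are Step \ref{2}.2. Let $V$ denote the volume of the fibres.

\begin{proposition}\label{p:vol}
We have $dV\in\cO^2$ and $\Delta_{g_B}z_l\in\cO^2$.
\end{proposition}

\begin{proof}
Let $\Theta$ be the K\"ahler form in the Calabi-Yau case and the parallel $4$-form otherwise. Put $\alpha=\Theta|_{Y_x}$ and $\tau(v,v')=\langle v\lrcorner\alpha,v'\lrcorner\alpha\rangle$. We claim that
\begin{equation}\label{e:iso}
\tau=c_x\,g|_{Y_x}+\cO^1,
\end{equation}
where $c_x\ge c>0$ is constant on each fibre. Since $\tau$ is adapted, it suffices to show that $\tau$ is pointwise a positive multiple of the metric up to $\cO^1$.

In the Calabi-Yau case, $(\nabla b_l\lrcorner\Theta)|_{Y_x}\in\cO^1$ by Proposition \ref{p:calc}(a). So the fibres are complex up to $\cO^1$, which gives the claim. In the other cases, $\R^k$ is the full space of parallel vector fields of the model, so it is closed under the cross product or the triple cross product. This leaves $k\in\{1,3\}$ for $G_2$ and $k\in\{1,2,4\}$ for ${\rm Spin}(7)$. If $\dim Y=4$, then the model fibre is calibrated by $\pm\Theta$, and $\alpha$ is a nonzero multiple of the volume form. If $k\le2$, then the group is transitive on orthonormal $k$-frames. The stabilizer, ${\rm SU}(3)$ or $G_2$, acts irreducibly on the orthogonal complement, on which $\Theta\ne0$. This proves \eqref{e:iso}.

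Let $H_l^Y$ be the restriction of $H_l$ to the fibre. By \eqref{e:cartan}, the form $(H_l\cdot\Theta)|_{Y_x}$ is exact. It differs from $H_l^Y\cdot\alpha$ by terms $v^\flat\wedge\alpha'$ with $v\in\cO^1$ and $\alpha'$ adapted, so $\Pi(H_l^Y\cdot\alpha)\in\cO^2$. Pairing with $\alpha=\Pi\alpha+\cO^1$ and using $\langle H_l^Y\cdot\alpha,\alpha\rangle=\langle H_l^Y,\tau\rangle$, we obtain $\int_{Y_x}\tr H_l^Y\in\cO^2$. Hence
\[
\partial_jV=\sum_l\int_{Y_x}(A^{-1})_{jl}\tr H_l^Y\in\cO^2 .
\]
Finally, the fibre integral of the closed form $*db_l$ is closed and equals $\pm V*_{g_B}dz_l+\cO^2$. This gives the second statement.
\end{proof}

Let $\nabla$ also denote the Levi-Civita connection of $g_B$ coupled to the flat connection of $\cH$, and put $\delta_B=-\sum e_j\lrcorner\nabla_{e_j}$.

\begin{proposition}\label{p:harm}
We have $\partial u\in\cO^1$, $g_B^{ij}\partial_i\partial_ju\in\cO^2$ and $\Delta_gu\in\cO^2$. Moreover $d\per{\varphi^a}$ and $\delta_B\per{\varphi^a}$ lie in $\cO^2$.
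\end{proposition}

\begin{proof}
The first statement holds because $A$ and $\varphi$ are adapted. Since $b$ is harmonic, $\Delta_gu=A^{ij}\partial_i\partial_ju=g_B^{ij}\partial_i\partial_ju+\cO^2$, so the third statement follows from the second.

An adapted function $f$ satisfies $\Delta_gf=-\Delta_Yf+A^{ij}X_iX_jf+\cO^2$. By Proposition \ref{p:calc}(c), the fibre mean of this expression is $g_B^{ij}\partial_i\partial_j\bar f+\cO^2$. The Bochner formula $\Delta_gA^{rs}=2\langle H_r,H_s\rangle$ now gives
\begin{equation}\label{e:A}
g_B^{ij}\partial_i\partial_j\bar A\in\cO^2 .
\end{equation}

Fix $a$, and put $w=\per{\varphi^a}$ and $w'=\per{{*\varphi^a}}$. By Proposition \ref{p:calc}(c), $dw$ and $dw'$ lie in $\cO^2$. Let $\star$ be the product of the Hodge star of $g_B$ and the Hodge star on $H^*(Y_x,\R)$, with signs chosen so that $\per{{*\omega}}=\star\per{\omega}+\cO^{s+1}$ for $\omega\in\cO^s$. Then $\nabla\star\in\cO^1$ and $w'=\star w+\cO^1$.

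Let $Z_l$ and $S_l\in\cO^1$ be the gradient and the Hessian of $z_l$ with respect to $g_B$. Proposition \ref{p:calc}(b) gives $\per{\nabla b_l\lrcorner\varphi^a}=Z_l\lrcorner w+\cO^2$. Applying Proposition \ref{p:calc}(c) to \eqref{e:cartan}, and then Cartan's formula on $\cB$, we find
\[
\per{H_l\cdot\varphi^a}=\nabla_{Z_l}w+S_l\cdot w+\cO^2,\qquad
-\star\per{H_l\cdot\varphi^a}=\nabla_{Z_l}w'+S_l\cdot w'+\cO^2 .
\]
By Proposition \ref{p:vol}, $\tr S_l\in\cO^2$, so $S_l\cdot w'=-\star(S_l\cdot w)+\cO^2$. Comparing the two formulas yields
\begin{equation}\label{e:flip}
\nabla w'=-\star\nabla w+\cO^2 .
\end{equation}

This identity has two consequences. First, $dw'\in\cO^2$ becomes $\delta_Bw\in\cO^2$. Second, differentiating \eqref{e:flip} shows that the curvature $R_{ij}\in\cO^1$ of $g_B$ satisfies $R_{ij}\cdot w'=-\star(R_{ij}\cdot w)+\cO^2$. But $R_{ij}$ is skew, so also $R_{ij}\cdot w'=\star(R_{ij}\cdot w)+\cO^2$. Hence $R_{ij}\cdot w\in\cO^2$, and the Weitzenb\"ock formula for $d\delta_B+\delta_Bd$ gives $g_B^{ij}\nabla_i\nabla_jw\in\cO^2$.

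It remains to pass to coordinate derivatives. Write $g_B=(G_{ij})$, with Christoffel symbols $\Gamma\in\cO^1$. Then
\[
G^{ij}\nabla_i\nabla_jw=G^{ij}\partial_i\partial_jw-(G^{ij}\partial_i\Gamma_j)\cdot w+\cO^2
\]
and
\[
2G^{ij}\partial_i\Gamma^l_{jr}=G^{ls}\big(G^{ij}\partial_i\partial_jG_{rs}+\partial_r\beta_s-\partial_s\beta_r\big)+\cO^2,
\]
where $\beta_s=G^{ij}\partial_iG_{js}$. The first term in the bracket lies in $\cO^2$ by \eqref{e:A}. The condition $\Delta_{g_B}z_l\in\cO^2$ says that $\beta=\frac12d\log\det G+\cO^2$, so $d\beta\in\cO^2$ as well.
\end{proof}

\subsection{The periods determine the fibre}
We turn to Step \ref{3}. The following local Torelli theorem is well known for the individual holonomy groups, see e.g.\ \cite{J}. We give a uniform proof.

\begin{proposition}\label{p:torelli}
A model on $\R^k\times Y$ which is sufficiently $C^9$-close to $(g_0,\varphi_0)$ and has the same periods is the pullback of $(g_0,\varphi_0)$ by a diffeomorphism of $Y$.
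\end{proposition}

\begin{proof}
Suppose that $(dz^2+g_i,\varphi_i)\to(g_0,\varphi_0)$ is a sequence of counterexamples. Since $Y$ has no parallel vector fields, the implicit function theorem lets us apply diffeomorphisms close to the identity so that ${\rm id}:(Y,g_i)\to(Y,g_Y)$ is harmonic. In this gauge the equation ${\rm Ric}(g_i)=0$ is elliptic, and its linearization is the Lichnerowicz Laplacian $\Delta_L$. Also, since $\varphi_i$ is parallel, the derivative of $\varphi_i-\varphi_0$ is controlled by that of $g_i-g_Y$. After dividing by its $C^0$ norm, the pair $(g_i-g_Y,\varphi_i-\varphi_0)$ therefore subconverges smoothly to some $(s,\phi)\ne0$.

We have $\Delta_Ls=0$ and $\phi=(\frac12s+\lambda)\cdot\varphi_0$ for a skew endomorphism $\lambda$. All components $\phi^a_I$ are exact on $Y$ because the periods agree. The function $\tr s$ is harmonic, hence constant. So the trace-free part $s^\circ$ of $s$, taken on $\R^k\times Y$, also lies in $\ker\Delta_L$. It follows that all components of $s^\circ\cdot\varphi_0^a$ are harmonic, and
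\[
0=\sum_a\int_Y\langle\phi^a,s^\circ\cdot\varphi_0^a\rangle=\frac12\sum_a\int_Y|s^\circ\cdot\varphi_0^a|^2 .
\]
In the second equality, the terms involving $\lambda$ cancel between each form and its Hodge dual by \eqref{e:alg}. The terms involving $\tr s$ vanish because $\langle\varphi_0^a,s^\circ\cdot\varphi_0^a\rangle=0$ by irreducibility.

Thus $s^\circ=0$. Since $s$ vanishes on $\R^k$, we get $s=0$. Then the components of $\phi$ are parallel and exact, so $\phi=0$, a contradiction.
\end{proof}

We now fix $\eta_0$ small enough for Proposition \ref{p:torelli} to apply in the next proof.

\begin{proposition}\label{p:deep}
For every $\eta>0$ there is $\delta>0$ such that every $x\in\cG\cap B_{9R}(p)$ with $\rho(x)\le\delta$ and $q(x)\le\delta$ is $\eta$-good, provided that $R\ge1/\delta$.
\end{proposition}

\begin{proof}
Take a sequence of such points $x_i\in M_i$ with $\delta_i\to0$. The manifolds are noncollapsed at $x_i$. Pass to a pointed limit $Z$ and to a limit $b^\infty$ of $b^i-b^i(x_i)$. Then $\nabla^2b^\infty=0$ near the limit fibre. By analyticity and (S3), this holds on the whole regular set of $Z$, and so the matrix $A$ of $b^\infty$ equals $I$ there.

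It follows that $\avg_{B_r(x_i)}|A-I|\to0$ for every $r$. The Bochner formula, integrated against a Cheeger-Colding cutoff function, then gives $\avg_{B_r(x_i)}|H|^2\to0$. By (S1), $Z=\R^k\times Z'$. The connected space $Z'$ contains the limit fibre as a compact open subset, so it equals that fibre.

Thus the convergence is smooth everywhere. The limit is a model that is $C\eta_0$-close to ours and has the same periods, so Proposition \ref{p:torelli} identifies the two. The inverse function theorem now provides $\eta$-good charts at $x_i$ for large $i$.
\end{proof}

\subsection{An almost subharmonic function}
Fix the constant $\delta$ that Proposition \ref{p:deep} gives for $\eta=\eta_0/2$, and assume $R\ge\max\{1/\delta,10L\}$. Then
\[
K=\{x\in\cG\cap B_{9R}(p):\rho\le\delta,\ q\le\delta\}
\]
is \emph{closed} in $B_{9R}(p)$. Put $\hat h=|H|+h\one_K$, and write $f^*(x)=\sup_{B_L(x)}f$. Balls of radius $L$ have bounded volume, so Fubini's theorem gives
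\begin{equation}\label{e:fubini}
\int f\hat h^2\le C\int f^*|H|^2\qquad(f\ge0).
\end{equation}
The next proposition is Step \ref{4}, and it is the core of the proof.

\begin{proposition}\label{p:F}
There are constants $c,c_0,C>0$ and a smooth function $F:B_{9R}(p)\to[0,C]$ with the following properties.

{\rm (a)} $|\nabla F|\le Ch\one_K$.

{\rm (b)} $F\le C\eta^2$ at $\eta$-good points for small $\eta$. Conversely, given $\eta$, a point is $\eta$-good if $F$ is small enough there and $R$ is large enough.

{\rm (c)} Let $D=\{F\ge c_0\}$. Every Lipschitz function $\chi\ge0$ supported in $B_{8R}(p)$ satisfies
\[
-\int\langle\nabla\chi,\nabla F\rangle\ge c\int\chi|H|^2-C\cE(\chi),\qquad
\cE(\chi)=\int|\nabla\chi|^*\big(\hat h^2+\hat h\one_D\big).
\]
\end{proposition}

\begin{proof}
Let $\sigma<\delta/4$ be a parameter. Until it is chosen, only constants written $C_\sigma$, and $c_0$, depend on it. Take a smooth nondecreasing function $\psi$ with
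\[
\psi(t)=\tfrac12t^2\ \text{on }[0,\sigma],\qquad\psi=\psi_\infty\ \text{on }[\delta,\infty),\qquad\psi'\le2\sigma,\qquad\psi''\ge-C\sigma,
\]
where $\psi_\infty$ is a constant. Take a smooth function $\zeta$ that decreases strictly from $1$ to $0$ on $[0,\delta]$ and vanishes beyond $\delta$. Define
\[
F=\psi_\infty-\zeta(q)\big(\psi_\infty-\psi(\rho)\big)\ \text{on }K,\qquad F=\psi_\infty\ \text{off }K .
\]
This function is smooth because $K$ is closed and contained in $\cG$. Part (a) is clear, and (b) follows from Proposition \ref{p:deep}.

Put $K'=\{x\in K:\rho\le\sigma,\ q\le\delta/2\}$. Proposition \ref{p:harm} gives
\[
\Delta\psi(\rho)\ge|\nabla u|^2\one_{\{\rho\le\sigma\}}-C\sigma h^2 .
\]
Also $|\nabla\psi(\rho)|\le C\sigma h$ and $|\nabla\zeta(q)|\le Ch^2$. Integrating by parts,
\begin{align}
-\int\langle\nabla\chi,\nabla F\rangle
&=\int_K\chi\big(\zeta\Delta\psi+\langle\nabla\zeta,\nabla\psi\rangle\big)+\int_K(\psi_\infty-\psi)\langle\nabla\chi,\nabla\zeta\rangle\notag\\
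&\ge c\int_{K'}\chi|\nabla u|^2-C\sigma\int_K\chi h^2-C\cE(\chi).\label{e:one}
\end{align}

We will show that the first term on the right controls the full energy:
\begin{equation}\label{e:two}
\int\chi|H|^2\le C\int_{K'}\chi|\nabla u|^2+C\sigma\int_K\chi h^2+C_\sigma\cE(\chi).
\end{equation}
Granting this, we finish as follows. By \eqref{e:fubini} and $\chi^*\le\chi+L|\nabla\chi|^*$, we have $\int_K\chi h^2\le C\int\chi|H|^2+C\cE(\chi)$. So (c) follows from \eqref{e:one} and \eqref{e:two} once $\sigma$ is small.

To prove \eqref{e:two}, we first compute the fibre integral $\pi_*\Xi$. By Proposition \ref{p:calc}(b), the classes $\per{\nabla b_j\lrcorner\varphi^a}$ and $\per{\nabla b_j\lrcorner{*\varphi^a}}$ agree up to $\cO^2$ with quadratic polynomials $P$ and $P'$ in $u$. By parts (a) and (c) of the same proposition,
\[
\pi_*\Xi=\sum\pm\langle P\wedge dP'\rangle+\cO^2 .
\]
Here the bracket is the cup product pairing on $\cH$, and the sum runs over $j$, $a$ and the bidegrees. Let $P_0$ and $P_0'$ be the values of $P$ and $P'$ at $u_0$, which are globally defined and have constant coefficients. Put
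\[
\lambda=\sum\pm\langle(P-P_0)\wedge dP'\rangle,\qquad\mu=\sum\pm\langle P_0\wedge(P'-P_0')\rangle .
\]
With suitable signs,
\begin{equation}\label{e:push}
\pi_*\Xi=\lambda+d\mu+\cO^2,\qquad|\lambda|\le C\rho|\nabla u|,\quad|d\lambda|\le C|\nabla u|^2,\quad|\mu|\le C .
\end{equation}

Let $\theta$ be a cutoff function equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put $\xi=\theta(\rho/\sigma)\theta(2q/\delta)$ on $K$ and $\xi=0$ elsewhere. Then $\xi$ is smooth, constant on fibres and supported in $K'$, with
\[
|\nabla\xi|\le C(|\nabla u|/\sigma+h^2).
\]
For a suitable $c_0=c_0(\sigma)>0$ we have $\{\xi<1\}\subset D$.

Now replace $\chi$ by $\tilde\chi=\chi+\xi(\bar\chi-\chi)$. On $K$, both $|\chi-\bar\chi|$ and $|\nabla\bar\chi|$ are at most $C|\nabla\chi|^*$. Hence $\int|\chi-\tilde\chi|e\le C\cE(\chi)$, and \eqref{e:exact} gives
\[
\int\tilde\chi e=-\int\big((1-\xi)d\chi+(\bar\chi-\chi)d\xi+\xi\,d\bar\chi\big)\wedge\Xi .
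\]
The first two terms are bounded by $C_\sigma\cE(\chi)$. The third is $\pm\int_\cB\xi\,d\bar\chi\wedge\pi_*\Xi$, and we insert \eqref{e:push}. The $\cO^2$ term contributes at most $C\cE(\chi)$. Since $d\xi$ vanishes off $D$,
\[
\Big|\int_\cB\xi\,d\bar\chi\wedge d\mu\Big|=\Big|\int_\cB d\xi\wedge d\bar\chi\wedge\mu\Big|\le C_\sigma\cE(\chi).
\]
Finally, $|\lambda|\le C\sigma|\nabla u|$ on $K'$, and therefore
\[
\Big|\int_\cB\xi\,d\bar\chi\wedge\lambda\Big|=\Big|\int_\cB\bar\chi\,(d\xi\wedge\lambda+\xi\,d\lambda)\Big|\le C\int_{K'}\chi\big(|\nabla u|^2+\sigma h^2\big),
\]
with $C$ independent of $\sigma$. This proves \eqref{e:two}.
\end{proof}

\subsection{From averages to pointwise bounds}
For Step \ref{5}.1 we use two consequences of ${\rm Ric}\ge0$ besides volume doubling. The first is the Li-Yau estimate \cite{LY} for the heat kernel,
\[
p_t(x,y)+\sqrt t\,|\nabla p_t(x,y)|\le\frac{Ce^{-d(x,y)^2/Ct}}{\vol B_{\sqrt t}(x)},\qquad
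p_t(x,y)\ge\frac{c}{\vol B_{\sqrt t}(x)}\ \text{ if }d(x,y)\le\sqrt t .
\]
The second is the Sobolev-Poincar\'e inequality \cite{SC}. Together with H\"older's inequality it gives a constant $\gamma=\gamma(n)>0$ such that
\begin{equation}\label{e:FK}
\avg_{B_r}f^2\le C\beta^{2\gamma}r^2\avg_{B_r}|\nabla f|^2
\end{equation}
whenever $\{f\ne0\}$ occupies at most a fraction $\beta\le\frac12$ of $B_r$.

\begin{proposition}\label{p:mono}
If $R$ is large enough and
\[
\epsilon=\avg_{B_{8R}(p)}F+\big(R^2\avg_{B_{10R}(p)}|H|^2\big)^{1/2}
\]
is small enough, both depending only on the model, then $F\le C\epsilon^{1/(n+1)}$ on $B_{3R}(p)$.
\end{proposition}

\begin{proof}
Fix $x\in B_{3R}(p)$. Put $r_j=2^{-j}R$ and $B_j=B_{r_j}(x)$, and define
\[
a_j=\avg_{B_j}F,\qquad E_j=r_j^2\avg_{B_j}|H|^2 .
\]
Let $r_*\ge L$ be a large constant. We prove by induction on $J$ that $a_J\le C_1\epsilon$ as long as $r_J\ge r_*$. For $J=0$ this follows from doubling. In the inductive step, doubling gives $a_j\le2^nC_1\epsilon$ for all $j\le J$.

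Let $\vartheta$ be a $1/R$-Lipschitz cutoff function equal to $1$ on $B_R(x)$ and supported in $\overline{B_{2R}(x)}$. Put
\[
\mathsf G=\int_{r_J^2}^{R^2}p_t(x,\cdot)\,dt,\qquad\chi=\vartheta\mathsf G .
\]
The heat kernel bounds and doubling give
\[
\chi\ge c\sum_{j=1}^J\frac{r_j^2\one_{B_j}}{\vol B_j},\qquad
|\nabla\chi|^*\le C\sum_{j=2}^J\frac{r_j\one_{B_j}}{\vol B_j}+\frac{CR\,\one_{B_{3R}(x)}}{\vol B_0}.
\]
On the support of $\nabla\vartheta$ we have $\mathsf G+R|\nabla\mathsf G|\le CR^2/\vol B_0$. Since $\Delta\mathsf G=p_{R^2}-p_{r_J^2}$, it follows that
\begin{align*}
-\int\langle\nabla\chi,\nabla F\rangle&=\int\vartheta F(p_{R^2}-p_{r_J^2})+\int F\langle\nabla\mathsf G,\nabla\vartheta\rangle-\int\mathsf G\langle\nabla\vartheta,\nabla F\rangle\\
&\le-ca_J+C\epsilon .
\end{align*}

Next we estimate $\cE(\chi)$. The last term in the bound for $|\nabla\chi|^*$ contributes at most $C\epsilon$. For $2\le j\le J$, \eqref{e:fubini} gives $r_j^2\avg_{B_j}\hat h^2\le CE_{j-1}$. The function $(F-c_0/2)_+$ is nonzero on at most a fraction $Ca_j$ of $B_j$. So \eqref{e:FK} yields $\avg_{B_j}\one_D\le Ca_j^{2\gamma}E_{j-1}$, and by Cauchy-Schwarz
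\[
r_j\avg_{B_j}\big(\hat h^2+\hat h\one_D\big)\le C\big(r_*^{-1}+a_j^\gamma\big)E_{j-1}.
\]
Proposition \ref{p:F}(c) now says that
\[
a_J+\sum_{j=1}^JE_j\le C\epsilon+C\big(r_*^{-1}+(2^nC_1\epsilon)^\gamma\big)\sum_{j=1}^{J-1}E_j,
\]
with $C$ independent of $C_1$ and $r_*$. Choose $C_1\ge C$, then $r_*$ large and $\epsilon$ small. The last sum is absorbed, and the induction closes.

Thus $\avg_{B_r(x)}F\le C_1\epsilon$ for some $r\in[r_*,2r_*]$. Since $|\nabla F|\le C$, we have $F\ge F(x)/2$ on a ball of radius $cF(x)$ about $x$. Volume comparison then gives $F(x)^{n+1}\le C\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By (S3), Gromov-Hausdorff convergence within $\cY$ is smooth. So the models with fibre in $\cY$ form a compact space, modulo diffeomorphisms of the fibre. For each such model $\mathfrak m$, Propositions \ref{p:mono} and \ref{p:F}(b) give $\epsilon(\mathfrak m)>0$ with the following property: if $\epsilon\le\epsilon(\mathfrak m)$ and $R$ is large, then all points of $B_{3R}(p)$ are $\eta'$-good. Here $\eta'=\eta'(\mathfrak m)\le\eta$ is a small constant fixed below. Choose $\eta_1(\mathfrak m)$ so that $F\le\epsilon(\mathfrak m)/2$ at $\eta_1(\mathfrak m)$-good points. The models whose points are $\eta_1(\mathfrak m)/2$-good for $\mathfrak m$ form a neighbourhood of $\mathfrak m$. Select finitely many models $\mathfrak m_1,\dots,\mathfrak m_l$ whose neighbourhoods cover the space.

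By (a) and (S1) there is a map $b$ on $B_{10R}(p)$ which is $o(1)$-splitting as $\varepsilon\to0$. Discard from the set in (b) the exceptional set of (S2). Along any sequence with $\varepsilon\to0$, the data $(g,\varphi,b-b(x))$ based at the remaining points $x$ subconverge smoothly to a model. Here we use that the limit of $b$ has parallel orthonormal gradients, which must be tangent to $\R^k$ because $b_1(Y)=0$.

So, for small $\varepsilon$, every remaining point is $\eta_1(\mathfrak m_i)$-good for some $i$. One of the models, $\mathfrak m$, accounts for a fraction $\kappa/2l$ of $B_R(p)$, and on this set its function $F$ is at most $\epsilon(\mathfrak m)/2$. By the Poincar\'e inequality, Proposition \ref{p:F}(a) and \eqref{e:fubini}, the mean oscillation of $F$ on $B_{8R}(p)$ is $o(1)$. Hence $\epsilon\le\epsilon(\mathfrak m)$, and every point of $B_{3R}(p)$ is $\eta'$-good.

Normalize $b(p)=0$ and transport the fibre through $p$ along horizontal lifts of rays. Since $|A-I|\le C\eta'$, this trivializes a component of $b^{-1}(B^k_{2R})$ as $B^k_{2R}\times Y$. The part $T$ over $B^k_{3R/2}$ contains $B_R(p)$. This proves (1) and (2).

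It remains to carry out Step \ref{5}.2. On $B^k_{2R}$ the map $u$ is single valued and $|u-u_0|\le C\eta'$. For a test function $\chi\ge0$ on this ball, \eqref{e:exact} and \eqref{e:push} give
\[
\int\chi|H|^2\le C\int\chi|\nabla u|^2+C\int|\nabla\chi|h^2 .
\]
Put $d(z)=2R-|z|$ and take $\chi=(e^{-|\cdot-z|/r}-e^{-d(z)/4r})_+$, where $r$ is a large constant. Then $|\nabla\chi|\le(\chi+e^{-d(z)/4r})/r$. By Fubini's theorem, the last integral can be absorbed up to an error $Cd(z)^ke^{-d(z)/4r}$. Since $h$ is bounded, we obtain for all $z$
\[
h(z)\le C\sup_{B_{d(z)/4}(z)}|\nabla u|+C/d(z).
\]
Thus $\Lambda=\sup d\,h<\infty$ satisfies $\Lambda\le C\sup d\,|\nabla u|+C$.

The operator $g_B^{ij}\partial_i\partial_j$ is a small perturbation of the Laplacian, so interior $W^{2,s}$ estimates with $s>k$ apply to Proposition \ref{p:harm}. They give
\[
|\nabla u|(z)\le C\Big(\eta'/t+t\sup_{B_t(z)}h^2\Big)\qquad(t\le d(z)/2).
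\]
Taking $t=\tau d(z)/(\Lambda+1)$, we find $\Lambda\le C(\eta'/\tau+\tau)(\Lambda+1)+C$. Choosing $\tau$ and then $\eta'$ small yields $\Lambda\le C$, which proves (3). The same estimates show, for each $\alpha<1$, that
\begin{equation}\label{e:holder}
h\le C/R\ \text{ on }T,\qquad\|u(R\,\cdot\,)\|_{C^{1,\alpha}(B^k_{3/2})}\le C_\alpha.\qedhere
\end{equation}
\end{proof}

\subsection{Splitting and collapsed limits}
We finish with Step \ref{6}.

\begin{proof}[Proof of Theorem \ref{B}(1)]
The set $\cY$ of factors $Y$ that occur is compact, by a diagonal argument. Suppose that $(M,R_i^{-2}g,p)\to\R^k$. By (S1) and (S2), all but a fraction $o(1)$ of $B_{R_i}(p)$ consists of points that are $o(1)$-close to $\R^k\times Y$ with $Y\in\cY$. Theorem \ref{A} therefore applies for every $\eta>0$. So $(M,g,p)$ is arbitrarily close to such products, and by compactness of $\cY$ it is one of them.
\end{proof}

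\begin{proof}[Proof of Theorem \ref{C}]
Again the set $\cY$ of limit fibres is compact. Let $x\in X$ be a point at which $\R^k$ is a tangent cone and $\nu'$ has positive lower density with respect to $\nu$. This holds for $\nu'$-almost every $x$, because $\nu'\le\nu$ and $\nu$ is doubling. For a suitable small $r$ and all large $i$, Theorem \ref{A} applies to $t_i^{-2}g_i$ with $R=r/t_i$, at points converging to $x$. Let $U$ be the union of the resulting neighbourhoods of all such $x$.

Pass to a subsequence along which the model is the same. The map $b$ is a Riemannian submersion onto $g_B$ up to an error $O(1/R)$, and its fibres have bounded diameter. By \eqref{e:holder}, the rescaled metrics $g_B$ subconverge to a $C^{1,\alpha}$ metric, which must be the metric of $X$ near $x$. This proves (1). Since $dV=O(R^{-2})$, we also see that $\nu$ is locally a constant multiple of the Riemannian measure on $U$.

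In case (2), the holonomy of the model fixes an associative $3$-plane, so it lies in ${\rm SU}(2)$. As $b_1(Y)=0$, the fibre is a $K3$ surface, with hyperk\"ahler triple $\omega_j$. Write $\varphi$ for the $3$-form. Its components $\varphi_I$ of vertical degree $1$ and $3$ lie in $\cO^1$ by Proposition \ref{p:calc}(a). So the span of the $X_j$ is associative up to $\cO^1$. Orient the fibres so that their intersection form has signature $(3,19)$. The components $\varphi_j$ of vertical degree $2$ then satisfy $\varphi_j\wedge\varphi_l=2(g_B)_{jl}\vol_{Y_x}+\cO^1$, and their classes $w_j=[\Pi\varphi_j]$ satisfy
\[
w_j\cdot w_l=2V(g_B)_{jl}+\cO^1 .
\]
By Proposition \ref{p:harm}, the $1$-form $w=\sum w_j\,dz_j$ is closed and coclosed up to $O(R^{-2})$. After rescaling the base by $1/R$ these errors are $O(R^{-1})$. In the limit, therefore, $V$ is constant and $w=df$ for a harmonic map $f$ into $H^2(K3,\R)$ which pulls the intersection form back to $2Vg_B$. Thus $f/\sqrt{2V}$ is a spacelike isometric immersion with zero mean curvature. Its image is smooth by elliptic regularity.

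To obtain coassociative fibres we follow McLean \cite{McL}. In a good chart, the graph of a map $v:Y\to\R^3$ is coassociative if and only if $\varphi$ restricts to zero on it. This restriction is always exact, since $H^3(Y,\R)=0$. For the model, its linearization at $v=0$ is $v\mapsto\pm d(\sum v_j\omega_j)$. This operator maps $C^{2,\alpha}$ onto the exact $C^{1,\alpha}$ $3$-forms, and its kernel consists of the constants.

So if $\eta$ is small, the implicit function theorem gives, for each $z$, a unique coassociative graph near $b^{-1}(z)$ on which $b$ has mean value $z$. By uniqueness it does not depend on the chart. The resulting family is $C^1$-close to the family of fibres of $b$, so it is again a fibration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(2)]
Write $M=\R^3\times Y_0$. We verify the two hypotheses of part (1) with $k=3$.

Suppose that $(M,g,x_i)\to Z=\R^3\times Y$. Then $Z$ is noncollapsed and bi-Lipschitz to $\R^3\times Y_0$, so $Y$ is compact and simply connected. By (S3), every tangent cone of $Z$ has the form $\R^3\times\R^4/\Gamma$ with $\Gamma$ acting freely on $S^3$. This cone is bi-Lipschitz to $\R^7$, in which the complement of a closed set of Hausdorff dimension $3$ is simply connected. Hence $\Gamma$ is trivial and $Y$ is smooth.

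It remains to find a Euclidean tangent cone at infinity. Let $(X,\nu)$ be any tangent cone at infinity. It is bi-Lipschitz to $\R^3$, with $\nu$ comparable to Lebesgue measure, so it has dimension $3$. Apply (S1) and (S2) on small balls about its regular points. A covering argument then shows that Theorem \ref{C} applies with $\nu'=\nu$. By the proof of that theorem, $U$ contains every point at which $\R^3$ is a tangent cone.

The tubes given by Theorem \ref{A} and the sets $B^3_r(z)\times Y_0$ can be nested alternately in one another. So each fibre $Y_x$ is homotopy equivalent to $M$ under inclusion. If $Y_0$ is also oriented with signature $(3,19)$, then $Y_x$ is homologous to $\{0\}\times Y_0$. In particular the limit of $V$ is $|\int_{Y_0}{*\varphi}|$ on every tube. Hence $\nu$ is a constant multiple of $3$-dimensional Hausdorff measure.

An ${\rm RCD}(0,N)$ space with this measure is a noncollapsed ${\rm RCD}(0,3)$ space \cite[Thm 1.2]{BG}; see also \cite{BGHZ}. In such a space, the points at which no tangent cone splits off $\R^2$ form a set of dimension at most $1$ \cite{DPG}. Every tangent cone of $X$ is bi-Lipschitz to $\R^3$, so one that splits off $\R^2$ is $\R^3$. Therefore the closed set $X\setminus U$ has dimension at most $1$.

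Let $a$ be a closed $2$-form on $Y_0$, pulled back to $M$. For a $4$-cycle $\Sigma$ homologous to $\{0\}\times Y_0$, put
\[
f_a(\Sigma)=\int_W\varphi\wedge a,\qquad\partial W=\Sigma-\{0\}\times Y_0 .
\]
This does not depend on $W$ because $H_5(M,\R)=0$. The function $z\mapsto f_a(\{z\}\times Y_0)$ is Lipschitz, so after rescaling it subconverges to a Lipschitz function $f_a$ on $X$.

If $x\in\{z\}\times Y_0$, then contracting $\R^3$ linearly to $z$ shows that $f_a(Y_x)=f_a(\{z\}\times Y_0)+O(1)$. Moreover
\[
\partial_jf_a(Y_x)=\int_{Y_x}X_j\lrcorner(\varphi\wedge a)=w_j\cdot[a]+O(1/R).
\]
So on $U$ we have $df_a=df\cdot[a]$, where $f$ is the harmonic map from the previous proof. In particular $f_a$ is harmonic on $U$, and $|\nabla f_a|^2\ge2V\,[a]\cdot[a]$. Since $f_a$ is Lipschitz and $X\setminus U$ has zero $2$-dimensional measure, $f_a$ is harmonic on all of $X$.

Let $[a]$ range over a positive $3$-plane, and argue as in \cite{CCM}. Each $|\nabla f_a|^2$ is bounded and subharmonic. By the weak Harnack inequality, it converges in mean to its supremum on large balls. Gradients of harmonic functions converge strongly under measured Gromov-Hausdorff convergence \cite{AH}. So a tangent cone at infinity of $X$ carries three harmonic functions whose gradients have a constant positive definite Gram matrix, and it therefore splits off $\R^3$ \cite{ABS}. Being bi-Lipschitz to $\R^3$, it equals $\R^3$. It is also a tangent cone at infinity of $M$, so part (1) applies. The factor $Y$ is then a hyperk\"ahler $K3$ surface, as in the proof of Theorem \ref{C}.
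\end{proof}

\begin{rk}\label{r:tn}
The Taub-NUT metric is hyperk\"ahler, its tangent cone at infinity is $\R^3$, and it converges to $\R^3\times S^1$ along every divergent sequence of points. It does not split. Its harmonic functions of linear growth give nonzero exact $L^2$ harmonic $2$-forms, as Conlon and Hein observed \cite{CH}. So Theorems \ref{A} and \ref{B}(1) fail without the condition $b_1=0$. The step that breaks down is Proposition \ref{p:calc}(b). The curvature $[X_i,X_j]$ of the circle bundle is linear in $H$ and has nonzero harmonic part, and its flux through large spheres is the energy of the nut. Our results also make no claim about singular fibres: the structure of $X\setminus U$ in Theorem \ref{C} is left open.
\end{rk}

\begin{thebibliography}{99}
\bibitem{AH} L. Ambrosio, S. Honda, \emph{Local spectral convergence in ${\rm RCD}^*(K,N)$ spaces}, Nonlinear Anal. 177 (2018).
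\bibitem{An} M. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).
\bibitem{ABS} G. Antonelli, E. Bru\`e, D. Semola, \emph{Volume bounds for the quantitative singular strata of non collapsed RCD metric measure spaces}, Anal. Geom. Metr. Spaces 7 (2019).
\bibitem{BG} C. Brena, L. Gennaioli, \emph{Improvement of the dimension bound for unweighted RCD spaces}, arXiv:2608.30684.
\bibitem{BGHZ} C. Brena, N. Gigli, S. Honda, X. Zhu, \emph{Weakly non-collapsed RCD spaces are strongly non-collapsed}, J. Reine Angew. Math. 794 (2023).
\bibitem{CC1} J. Cheeger, T. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).
\bibitem{CC2} J. Cheeger, T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below, I, II}, J. Differential Geom. 46 (1997) and 54 (2000).
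\bibitem{CCM} J. Cheeger, T. Colding, W. Minicozzi, \emph{Linear growth harmonic functions on complete manifolds with nonnegative Ricci curvature}, Geom. Funct. Anal. 5 (1995).
\bibitem{CN} J. Cheeger, A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).
\bibitem{CT} J. Cheeger, G. Tian, \emph{Curvature and injectivity radius estimates for Einstein 4-manifolds}, J. Amer. Math. Soc. 19 (2006).
\bibitem{CoN} T. Colding, A. Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012).
\bibitem{CH} R. Conlon, H.-J. Hein, \emph{Asymptotically conical Calabi-Yau manifolds, I}, Duke Math. J. 162 (2013).
\bibitem{Dai} X. Dai, \emph{A positive mass theorem for spaces with asymptotic SUSY compactification}, Comm. Math. Phys. 244 (2004).
\bibitem{DPG} G. De Philippis, N. Gigli, \emph{Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018).
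\bibitem{Don} S. Donaldson, \emph{Adiabatic limits of co-associative Kovalev-Lefschetz fibrations}, Progr. Math. 324, Birkh\"auser, 2017.
\bibitem{HL} F. R. Harvey, H. B. Lawson, \emph{An introduction to potential theory in calibrated geometry}, Amer. J. Math. 131 (2009).
\bibitem{Hein} H.-J. Hein, \emph{A Liouville theorem for the complex Monge-Amp\`ere equation on product manifolds}, Comm. Pure Appl. Math. 72 (2019).
\bibitem{HT1} H.-J. Hein, V. Tosatti, \emph{Higher-order estimates for collapsing Calabi-Yau metrics}, Camb. J. Math. 8 (2020).
\bibitem{HT2} H.-J. Hein, V. Tosatti, \emph{Smooth asymptotics for collapsing Calabi-Yau metrics}, Comm. Pure Appl. Math. 78 (2025).
\bibitem{J} D. Joyce, \emph{Compact manifolds with special holonomy}, Oxford University Press, 2000.
\bibitem{LLZ} C. Li, J. Li, X. Zhang, \emph{A mean value formula and a Liouville theorem for the complex Monge-Amp\`ere equation}, Int. Math. Res. Not. (2020).
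\bibitem{LY} P. Li, S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).
\bibitem{MM} R. Mazzeo, R. Melrose, \emph{The adiabatic limit, Hodge cohomology and Leray's spectral sequence for a fibration}, J. Differential Geom. 31 (1990).
\bibitem{McL} R. McLean, \emph{Deformations of calibrated submanifolds}, Comm. Anal. Geom. 6 (1998).
\bibitem{NZ} A. Naber, R. Zhang, \emph{Topology and $\epsilon$-regularity theorems on collapsed manifolds with Ricci curvature bounds}, Geom. Topol. 20 (2016).
\bibitem{SC} L. Saloff-Coste, \emph{A note on Poincar\'e, Sobolev, and Harnack inequalities}, Int. Math. Res. Not. (1992).
\bibitem{SW} U. Semmelmann, G. Weingart, \emph{The standard Laplace operator}, Manuscripta Math. 158 (2019).
\end{thebibliography}

\end{document}
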